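\documentclass[11pt,letterpaper]{article}
\usepackage{parskip}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{optimization}[theorem]{Optimization}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\newcommand{\poly}{\mathrm{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\agree}{agree}

\title{The List-Decoding Radius of Concatenated Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines how far a concatenated code can be list-decoded when only the distances of its two components are known, and gives an efficient decoder that reaches this radius when the outer code is a Reed-Solomon code. Guruswami asked whether such codes, with an arbitrary inner code, can be efficiently decoded up to the Johnson radius of their designed distance. We show that they can, and that one can often go further.

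Over large alphabets, we give a formula for the optimal radius and show that it exceeds the Johnson radius for every pair of distances. The formula is built from Kopparty and Sha's threshold for list-decoding with one hint, which turns out to govern the worst case for an inner block. For binary codes, the optimal radius exceeds the Johnson radius as soon as the outer rate is more than half the inner distance. At infinitely many rates, our radius cannot be improved even for linear codes with a Reed-Solomon outer code.
\end{abstract}

\section{Introduction}

This paper determines the number of errors from which a concatenated code is guaranteed to be list-decodable, given the distances of its outer and inner codes, and shows how to correct that many errors efficiently when the outer code is a Reed-Solomon code. The usual estimate multiplies the two distances and applies the Johnson bound. We show that this estimate can be met by an algorithm, and that for a wide range of parameters it is too pessimistic.

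We begin with some notation. Let $C\subseteq\Gamma^n$ be an \emph{outer} code of relative distance at least $1-R$. For a Reed-Solomon code of dimension $k$ we can take $R=(k-1)/n$, which is essentially the rate. Let $\varphi:\Gamma\to\Sigma^m$ be an \emph{inner} code of relative distance at least $\delta$, where $|\Sigma|=q$. Their concatenation consists of the words $(\varphi(c_1),\ldots,\varphi(c_n))$ for $c\in C$. Its relative distance is at least the \emph{designed distance} $\delta(1-R)$. The Johnson bound~\cite{Joh62} therefore promises small lists up to radius $J_q(\delta(1-R))$, where
\[
J_q(y)=\kappa\left(1-\sqrt{1-y/\kappa}\right),\qquad \kappa=1-1/q .
\]
We write $q=\infty$ and $\kappa=1$ for the large-alphabet setting, in which the size of $\Sigma$ is unrestricted.

Forney~\cite{For66} introduced concatenated codes and decoded them up to half the designed distance. After giving their list-decoder for Reed-Solomon codes~\cite{GS99}, Guruswami and Sudan extended it to concatenations with special inner codes, such as the Hadamard code~\cite{GS00}. For an \emph{arbitrary} inner code, they reached the radius $J_q(\delta)-\sqrt{\delta R}$~\cite{GS02}. This approaches the Johnson radius as $R\to0$, but it is negative for moderate $R$. Guruswami~\cite[Chapter~8]{Gur04} asked whether every such concatenated code can be efficiently decoded up to $J_q(\delta(1-R))$, or at least always beyond half the designed distance.

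Larger radii are known for special outer codes. An outer code that is list-recoverable up to capacity yields radii approaching $(1-R)J_q(\delta)$, which is at least the radius in this paper. Folded Reed-Solomon codes have this property~\cite{GR08}. So do Reed-Solomon codes over prime fields~\cite{Jer26}, following the recent breakthrough~\cite{BCPZZ26} (see also~\cite{HKS26}). However, a linear concatenated code over $\F_q$, such as a code of Forney or Justesen~\cite{Jus72}, has its outer code over an extension of $\F_q$. The prime-field results do not cover these fields, and Alrabiah, Goyal and Guruswami~\cite{AGG26} showed that they are false there in general.

Our approach comes from the work of Kopparty and Sha~\cite{KS26} on list-decoding with \emph{hints}. They showed that one codeword unusually close to the received word forces almost all other codewords farther away than the Johnson bound predicts. They described this effect by a convex program and used its solution as weights in the Guruswami-Sudan decoder. They also suggested that their methods might be useful for concatenated codes. We apply their idea within each inner block, where the hint is free: it is the nearest inner codeword.

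Our main results are as follows.
\begin{itemize}
\item For every alphabet size, we identify the radius $\rho_q^*(\delta,R)$ at which the worst-case list size of concatenated codes changes from constant to exponential.
\item Over large alphabets, we give a formula for this radius. It is always strictly larger than the Johnson radius of the designed distance.
\item Over a fixed alphabet, we give an explicit lower bound on this radius, which is exact at high and low outer rates. It exceeds the Johnson radius whenever $R>\delta/(4\kappa)$.
\item For every Reed-Solomon outer code and every inner code, we decode up to $\rho_q^*(\delta,R)$ in polynomial time. In particular, the answer to Guruswami's question is yes.
\end{itemize}

The closest recent result is due to Jeronimo, Srivastava and Tulsiani~\cite[Section~8]{JST23}. From an outer decoder of radius $\delta_{\mathrm{dec}}$ they obtain the radius $J_q(\delta\,\delta_{\mathrm{dec}})$, which is $J_q(\delta(1-\sqrt R))$ with the Guruswami-Sudan decoder. They reach the Johnson radius itself for certain expander-based outer codes. Our decoder is closer to that of Koetter and Vardy~\cite{KV02,KV03}, who optimized the weights of the Guruswami-Sudan algorithm for additive cost functions. We claim no novelty for the form of the weights. With these weights, reaching the Johnson radius takes only a short argument, which may be known to experts. Our main contribution is to pass that radius and find the optimal one.

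As an example, concatenate a Reed-Solomon code of rate $1/2$ with any binary code of distance $1/4$. The bound of~\cite{GS02} is vacuous, and that of~\cite{JST23} is about $0.0381$. Half the designed distance is $0.0625$, and the Johnson radius is about $0.0670$. We decode up to about $0.0701$, and no larger radius follows from the two distances.

\subsection{Results}

Throughout, $0<R<1$ and $0<\delta<\kappa$. (By the Plotkin bound, this covers all families of inner codes of positive rate.) We often use the inner \emph{maximum agreement} $\alpha=1-\delta$. The radius is $\rho_q^*=1-\beta_q^*$, where $\beta_q^*$ is the optimum of Optimization~\ref{opt:main}, a program that does not involve the block length.

\textbf{Theorem 1. } (Theorem~\ref{thm:threshold}, restated)
{\em Every $q$-ary concatenated code with inner distance $\delta$ and outer distance $1-R$ has at most $1/(R\epsilon)$ codewords in any ball of radius $\rho_q^*-\epsilon$. Conversely, for every $\epsilon>0$, there are such codes with $\exp(\Omega(n))$ codewords in a ball of radius $\rho_q^*+\epsilon$.}

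Over large alphabets, we solve the program in terms of the function
\begin{equation}\label{eq:h}
h(\eta)=\alpha+\min\left\{\sqrt{\frac{\alpha(\eta-\alpha)(1-\eta)}{\eta}},\ 1-\eta\right\},\qquad \sqrt\alpha\le\eta\le1 .
\end{equation}
This is the agreement threshold of~\cite{KS26} for list-decoding with one hint of agreement $\eta$.

\textbf{Theorem 2. } (Theorems~\ref{thm:large}, \ref{thm:closed} and~\ref{thm:strict}, restated)
{\em Over large alphabets,
\[
1-\rho_\infty^*=\min_{\lambda\ge\delta/2}\ \max_{\sqrt\alpha\le\eta\le1}\left(\lambda R+h(\eta)+\frac{(\eta-h(\eta))^2}{4\lambda}\right),
\]
and $\rho_\infty^*>J_\infty(\delta(1-R))$ for all $\delta,R\in(0,1)$. If $\delta\le4/5$, then
\[
\rho_\infty^*=\begin{cases}
1-\sqrt\alpha-\dfrac{\delta(1+\sqrt\alpha)}{4\sqrt\alpha}\,R, & \sqrt R\le \dfrac{2\sqrt\alpha}{1+\sqrt\alpha},\\[10pt]
\delta(1-\sqrt R), & \text{otherwise.}
\end{cases}
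\]}

For finite $q$, set $R_0=\delta/(4\kappa)$ and $R_1=\bigl(\delta/(2J_q(\delta))\bigr)^2$, and define
\begin{equation}\label{eq:rho}
\rho_q(R)=\begin{cases}
J_q(\delta(1-R)), & R\le R_0,\\
\delta/2-J_q(\delta)\,(R-R_0), & R_0\le R\le R_1,\\
\delta(1-\sqrt R), & R\ge R_1.
\end{cases}
\end{equation}

\textbf{Theorem 3. } (Theorem~\ref{thm:small}, restated)
{\em We have $\rho_q^*\ge\rho_q(R)$, and $\rho_q(R)>J_q(\delta(1-R))$ whenever $R>R_0$. Moreover, $\rho_q^*=\rho_q(R)$ if $R\ge R_1$, or if $(q-1)\sqrt R\le J_q(\delta(1-R))$. When $q=2$ and $2/\delta$ is an integer, equality holds for all $R\ge R_0=\delta/2$.}

For the remaining parameters we do not have a formula for $\rho_q^*$, although it can be computed to any accuracy (Remark~\ref{rem:compute}). The decoder reaches $\rho_q^*$ in all cases.

\textbf{Theorem 4. } (Theorem~\ref{thm:decode}, restated)
{\em The concatenation of any Reed-Solomon code over $\F_Q$ with any $q$-ary inner code of distance $\delta$ can be list-decoded up to radius $\rho_q^*-\epsilon$ in time $\poly(n,m,Q,1/\epsilon)$.}

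The outer codes in the converse of Theorem~1 are nonlinear. Using~\cite{AGG26}, we also show that at infinitely many rates the radius in Theorem~4 is optimal for linear codes with a Reed-Solomon outer code (Theorem~\ref{thm:rs-tight}).

\subsection{Proof Overview}

\subsubsection{Upper bounds on list size}

A list of outer codewords induces a distribution $p_i$ on the inner codewords in each block $i$. Let $s_{i,a}$ be the agreement of the inner codeword $\varphi(a)$ with the $i$th received block. The average agreement of the list with the received word is the average of $\langle p_i,s_i\rangle$. For a long list, the outer distance forces the average of $\|p_i\|^2$ to be at most about $R$. A Lagrange multiplier $\lambda$ for this constraint separates the blocks, so we are left with bounding $\langle p,s\rangle-\lambda\|p\|^2$ in a single block.

\paragraph{Large alphabets.}
One candidate for the worst case puts mass $x$ on a hint of agreement $\eta$ and spreads the rest over many codewords of agreement $h(\eta)$. This gives $x\eta+(1-x)h(\eta)-\lambda x^2$. The main step is to show that several nearby codewords never do better. We find a level $\tau$ at which
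\[
\sum_{a:\,s_a>\tau}\frac{(s_a-\tau)^2}{s_a-\alpha}\le1-\frac{\tau^2}{\alpha}.
\]
The quantity we need to bound is the same sum without the denominators. The nearest codeword has the largest denominator, so the budget on the right is best spent on it alone. Lemma~\ref{lem:one-hint} makes this precise.

\paragraph{Small alphabets.}
Here we use two bounds for a block, one from the Johnson argument and one from the triangle inequality. The triangle inequality is stronger when $p$ is concentrated. The function~\eqref{eq:rho} joins the two bounds by a tangent line.

\subsubsection{Lower bounds on list size}

We take a nearly optimal solution of the program and merge the finitely many inner configurations in it into one inner code. As in~\cite{KS26}, we then sample the codewords at random according to this solution.

\subsubsection{Decoding algorithm for RS outer codes}

In each block, the decoder computes the distribution $p_i$ that maximizes $\langle p_i,s_i\rangle-\lambda\|p_i\|^2$, and it passes these distributions to the Guruswami-Sudan algorithm as weights. Optimality of $p_i$ turns high agreement with the received word into high weight. The AM-GM inequality then gives exactly the condition that the algorithm needs.

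\subsubsection{Organization}

Section~\ref{sec:prelim} sets up notation and proves the basic inequalities for a block. Section~\ref{sec:threshold} introduces the program and proves Theorem~1. Sections~\ref{sec:large} and~\ref{sec:small} analyze the program for large and small alphabets. Section~\ref{sec:decode} gives the decoder.

\subsection*{AI use}
The results and the text of this paper were produced by an AI model.

\section{Preliminaries and Notation}\label{sec:prelim}

For words $x,y$ of equal length, $\agree(x,y)$ is the fraction of positions at which they are equal. We write $t_+=\max(t,0)$, and $\|\cdot\|$ is the Euclidean norm. Our assumption on $\delta$ says that $1/q<\alpha<1$. The function $J_q$ is the inverse of $e\mapsto 2e-e^2/\kappa$ on $[0,\kappa]$, so it is increasing and convex.

\subsection{Concatenated codes}

We allow a different inner code in each position.

\begin{definition}
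A \emph{$(q,\alpha,R)$-concatenated code} consists of a code $C\subseteq\Gamma^n$ and maps $\varphi_1,\ldots,\varphi_n:\Gamma\to\Sigma^m$, with $|\Sigma|=q$, such that $\agree(c,c')\le R$ for distinct $c,c'\in C$, and $\agree(\varphi_i(a),\varphi_i(a'))\le\alpha$ for all $i$ and all distinct $a,a'\in\Gamma$. Its codewords are $\varphi(c)=(\varphi_1(c_1),\ldots,\varphi_n(c_n))$ for $c\in C$. If $q=\infty$, then $\Sigma$ may be any finite set.
\end{definition}

For a received word $r=(r_1,\ldots,r_n)$ with $r_i\in\Sigma^m$, let $s_{i,a}=\agree(\varphi_i(a),r_i)$. Then
\[
\agree(\varphi(c),r)=\frac1n\sum_{i=1}^n s_{i,c_i}.
\]

\subsection{Blocks}

Reading words at a uniformly random position turns them into random variables. This lets us describe an inner block without reference to its length.

\begin{definition}[Block]
A \emph{$(q,\alpha)$-block} $\B$ consists of finitely many jointly distributed $\Sigma$-valued random variables $Y$ and $(X_a)_a$, with $\Pr[X_a=X_{a'}]\le\alpha$ for $a\ne a'$, together with a probability vector $p=(p_a)_a$. With $s_a=\Pr[X_a=Y]$, its \emph{value} and its \emph{cost} are
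\[
v(\B)=\langle p,s\rangle,\qquad u(\B)=\|p\|^2 .
\]
\end{definition}

Thus $r_i$, the words $\varphi_i(a)$, and any distribution on $\Gamma$ form a block. Two other examples will be useful. The \emph{uniform block} has $K$ variables $X_a$, with all variables independent and uniform and with $p$ uniform. Its cost is $1/K$. (For $q=\infty$, use an alphabet of size more than $1/\alpha$.) The block with a single variable $X_1=Y$ has cost $1$ and value $1$.

\begin{lemma}\label{lem:basic}
Let a $(q,\alpha)$-block have value $v$ and cost $u$, and let $e=1-v$. Then
\begin{enumerate}[(a)]
\item $e\ge J_q(\delta(1-u))$ and $v^2\le\alpha+\delta u$;
\item $e\ge\min\{\delta/2,\ \delta(1-\sqrt u)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the usual proof of the Johnson bound. Let $\mu(\sigma)=\sum_ap_a\1[X_a=\sigma]$, so that $\E\,\mu(Y)=v$. By Cauchy-Schwarz and Jensen's inequality,
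\[
\alpha+\delta u\ \ge\ \sum_{a,a'}p_ap_{a'}\Pr[X_a=X_{a'}]
=\E\sum_\sigma\mu(\sigma)^2\ \ge\ v^2+\frac{e^2}{q-1},
\]
where the last term is $0$ if $q=\infty$. This gives the second claim. It also rearranges to $2e-e^2/\kappa\ge\delta(1-u)$, which gives the first.

For (b), let $e_a=1-s_a$, and let $e_1$ be the smallest of these numbers. If $e_1\ge\delta/2$, we are done. Otherwise, use the triangle inequality $e_a\ge\delta-e_1$ for $a\ne1$ and the bound $p_1\le\sqrt u$ to get
\[
e\ \ge\ p_1e_1+(1-p_1)(\delta-e_1)\ \ge\ \sqrt u\,e_1+(1-\sqrt u)(\delta-e_1).
\]
The right side is linear in $e_1\in[0,\delta/2]$, with values $\delta(1-\sqrt u)$ and $\delta/2$ at the endpoints.
\end{proof}

\section{The list-decoding threshold of concatenated codes}\label{sec:threshold}

We will show that the threshold is the optimum of the following program.

\begin{optimization}\label{opt:main}
The parameters are $q$, $\alpha$ and $R\in(0,1]$. The variables are a finite list of $(q,\alpha)$-blocks $\B_j$ and a probability vector $(\theta_j)_j$.
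\begin{align*}
\sup\quad & \sum_j\theta_j\,v(\B_j)\\
\text{s.t.}\quad & \sum_j\theta_j\,u(\B_j)\le R .
\end{align*}
\end{optimization}

Let $\beta^*(R)=\beta_q^*(\alpha,R)$ be the optimum, and let $\rho_q^*=1-\beta_q^*$. Uniform blocks show that the program is feasible. Since solutions can be mixed, $\beta^*$ is a concave nondecreasing function from $(0,1]$ to $[0,1]$. In particular, it is continuous on $(0,1)$. Also, $\beta^*(1)=1$. For $\lambda\ge0$, define
\[
\Phi(\lambda)=\sup_{\B}\ \bigl(v(\B)-\lambda u(\B)\bigr).
\]
This function is nonincreasing, and uniform blocks show that it is nonnegative.

\begin{lemma}[Duality]\label{lem:dual}
Let $R\in(0,1)$. Then $\beta^*(R)\le\Phi(\lambda)+\lambda R$ for every $\lambda\ge0$, with equality for some $\lambda^*\in[\delta/2,\,1/R]$.
\end{lemma}

\begin{proof}
The inequality follows by averaging $v(\B_j)\le\Phi(\lambda)+\lambda u(\B_j)$. By concavity, there is a $\lambda^*$ with
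\begin{equation}\label{eq:support}
\beta^*(u)\le\beta^*(R)+\lambda^*(u-R)\qquad\text{for all }u\in(0,1].
\end{equation}
Every block satisfies $v(\B)\le\beta^*(u(\B))$, so $\Phi(\lambda^*)\le\beta^*(R)-\lambda^*R$. Letting $u\to0$ in~\eqref{eq:support} gives $\lambda^*\le1/R$. By Lemma~\ref{lem:basic}(a) and Jensen's inequality,
\[
\beta^*(R)\le\sqrt{1-\delta(1-R)}\le1-\delta(1-R)/2.
\]
Taking $u=1$ in~\eqref{eq:support} therefore gives $\lambda^*\ge\delta/2$.
\end{proof}

\begin{theorem}\label{thm:threshold}
Let $\beta^*=\beta^*_q(\alpha,R)$ and $\epsilon>0$.
\begin{enumerate}[(a)]
\item In a $(q,\alpha,R)$-concatenated code, any set of codewords whose average agreement with a word $r$ is at least $\beta^*+\epsilon$ has size at most $1/(R\epsilon)$.
\item For all large $n$, there are a $(q,\alpha,R)$-concatenated code and a word $r$ such that $\exp(\Omega(n))$ codewords have agreement at least $\beta^*-\epsilon$ with $r$. The code uses a single inner code, which does not depend on $n$.
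\end{enumerate}
\end{theorem}

\begin{proof}[Proof of the upper bound]
Let $L\subseteq C$ be the set of outer codewords in question, and let $p_{i,a}=\Pr_{c\sim L}[c_i=a]$. Then
\[
\frac1n\sum_i\|p_i\|^2=\E_{c,c'\sim L}[\agree(c,c')]\le R+\frac1{|L|}.
\]
Each position $i$ gives a block, so by Lemma~\ref{lem:dual},
\[
\beta^*+\epsilon\ \le\ \frac1n\sum_i\langle p_i,s_i\rangle\ \le\ \Phi(\lambda^*)+\lambda^*\Bigl(R+\frac1{|L|}\Bigr)=\beta^*+\frac{\lambda^*}{|L|}.
\]
Hence $|L|\le\lambda^*/\epsilon\le1/(R\epsilon)$.
\end{proof}

\begin{proof}[Proof of the lower bound]
Let $\beta=\beta^*-\epsilon$, and take a feasible solution of value more than $\beta$. After mixing in a small amount of a uniform block of cost less than $R$, we have
\begin{equation}\label{eq:strict}
\sum_j\theta_jv(\B_j)>\beta,\qquad\sum_j\theta_ju(\B_j)<R .
\end{equation}
If $q=\infty$, replace $q$ by any integer larger than $1/\alpha$ and than the alphabets of these blocks. Identify $\Sigma$ with $\mathbb Z_q$.

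We first build the inner code. Realize the blocks independently, and add to all the variables of $\B_j$ a common uniform shift, independently for each $j$. Agreement probabilities within a block are unchanged, and variables from different blocks agree with probability $1/q<\alpha$. Next, with a small positive probability, replace all the variables by independent uniform symbols. Now any two $X$-variables agree with probability strictly less than $\alpha$, and~\eqref{eq:strict} still holds. These strict inequalities survive if we approximate the joint law closely by a law whose probabilities are multiples of $1/m$, for a large $m$. List its outcomes, with multiplicity, as $m$ positions. The $X$-variables become the words of an inner code $\varphi:\Gamma\to\Sigma^m$ of maximum agreement at most $\alpha$. The variable $Y$ of $\B_j$ becomes a word $y_j$, and the probability vector of $\B_j$ becomes a distribution $p^{(j)}$ on $\Gamma$.

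We now build the outer code. Split $[n]$ into parts $I_j$ of sizes $\theta_jn\pm1$, and set $r_i=y_j$ for $i\in I_j$. Sample $c\in\Gamma^n$ by drawing $c_i\sim p^{(j)}$ independently for $i\in I_j$, and let $c'$ be an independent copy. By~\eqref{eq:strict}, there is a constant $\gamma>0$ such that for all large $n$,
\[
\E[\agree(\varphi(c),r)]\ge\beta+\gamma,\qquad\E[\agree(c,c')]\le R-\gamma .
\]
Both agreements are averages of $n$ independent variables in $[0,1]$. By Hoeffding's inequality, each of the events $\agree(\varphi(c),r)<\beta$ and $\agree(c,c')>R$ has probability at most $\exp(-2\gamma^2n)$. Draw $\lfloor\exp(\gamma^2n/2)\rfloor$ samples. By a union bound, with positive probability no such event occurs for any sample or pair of samples. The samples are then distinct, since $R<1$, and they form the required outer code.
\end{proof}

\begin{remark}[Computing the threshold]\label{rem:compute}
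Replacing $p$ by the empirical distribution of $K$ samples from $p$ preserves the value of a block in expectation and raises its expected cost by at most $1/K$. So consider Optimization~\ref{opt:main} with budget $R+1/K$, restricted to blocks with $K$ variables $X_a$ and with all $p_a$ multiples of $1/K$. By Lemma~\ref{lem:dual}, its optimum lies in $[\beta^*,\beta^*+1/(RK)]$. There are finitely many such $p$, and for each of them the best joint law is the solution of a linear program.
\end{remark}

\section{The threshold for \texorpdfstring{$q$}{q} large}\label{sec:large}

In this section $q=\infty$. With $h$ as in~\eqref{eq:h}, define
\[
\Psi(\lambda)=\max_{\sqrt\alpha\le\eta\le1}\left(h(\eta)+\frac{(\eta-h(\eta))^2}{4\lambda}\right).
\]

\begin{theorem}\label{thm:large}
For all $\alpha,R\in(0,1)$, we have $\beta_\infty^*(\alpha,R)=\min_{\lambda\ge\delta/2}\bigl(\Psi(\lambda)+\lambda R\bigr)$.
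\end{theorem}

Before the proof, we record some facts about $h$. For $\eta\in[\sqrt\alpha,1]$, write
\[
d=\eta-\alpha,\qquad f=1-\eta,\qquad b=\sqrt{\alpha df/\eta},
\]
so that $d>0$, $d+f=\delta$ and $h(\eta)=\alpha+\min(b,f)$. Let
\[
g(y)=1-\frac{(\alpha+y)^2}{\alpha}=\delta-2y-\frac{y^2}{\alpha}.
\]
Expanding both sides shows that
\begin{equation}\label{eq:identity}
g(y)-\frac{(d-y)^2}{d}=\frac{\eta}{\alpha d}\,(b^2-y^2).
\end{equation}
In particular, $d\,g(b)=(d-b)^2\ge0$, so $\alpha+b\le\sqrt\alpha$. Thus $\alpha\le h(\eta)\le\sqrt\alpha$ and $0\le\eta-h(\eta)\le\delta$. At the endpoints, $h(\sqrt\alpha)=\sqrt\alpha$ and $h(1)=\alpha$.

We also need a weighted second moment bound, of the kind used by Chung and Erd\H{o}s~\cite{CE52} and Gallot~\cite{Gal66}. In any block, $\Pr[X_a=X_{a'}=Y]\le\alpha$ for $a\ne a'$. So for any weights $z_a\ge0$ with sum $Z$, the variable $T=\sum_az_a\1[X_a=Y]$ satisfies
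\begin{equation}\label{eq:moment}
\E\,T=\sum_az_as_a,\qquad \E\,T^2\le\alpha Z^2+\sum_az_a^2(s_a-\alpha).
\end{equation}

The next lemma is the heart of the argument. It says that any block is dominated by a mixture of two one-hint configurations, one with a hint of agreement $\eta$ and one with a hint of agreement $1$.

\begin{lemma}[One hint is the worst case]\label{lem:one-hint}
For every block, there are $\eta\in[\sqrt\alpha,1]$ and $\theta\in[0,1]$ such that $\tau=\theta h(\eta)+(1-\theta)\alpha$ satisfies
\[
\sum_a(s_a-\tau)_+^2\ \le\ \theta\,(\eta-h(\eta))^2+(1-\theta)\,\delta^2 .
\]
\end{lemma}

\begin{proof}
If every $s_a$ is at most $\sqrt\alpha$, take $\eta=\sqrt\alpha$ and $\theta=1$. Otherwise, let $\eta=\max_as_a$, and call one index attaining this maximum the hint.

\textbf{Case 1 ($f\le b$):} Here $h(\eta)=1+\alpha-\eta$. Every index $a$ other than the hint has $s_a+\eta-1\le\alpha$, that is, $s_a\le h(\eta)$. So $\theta=1$ works.

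\textbf{Case 2 ($b<f$):} Here $h(\eta)=\alpha+b$, and $b>0$ because $f>0$. For $\tau\in[\alpha,\eta]$, let $z_a=(s_a-\tau)_+/(s_a-\alpha)$ if $s_a>\alpha$, and let $z_a=0$ otherwise. The sum $Z$ of these weights is continuous in $\tau$. It is at least $1$ at $\tau=\alpha$, and it is $0$ at $\tau=\eta$. We can therefore fix $\tau\in[\alpha,\eta]$ with $\alpha Z=\tau$. Since $\E(1-T)^2\ge0$ and $z_a^2(s_a-\alpha)=z_a(s_a-\tau)$, the bounds~\eqref{eq:moment} give
\[
1\ \ge\ 2\E\,T-\E\,T^2\ \ge\ \sum_az_a(s_a-\tau)+2\tau Z-\alpha Z^2=\sum_az_a(s_a-\tau)+\frac{\tau^2}{\alpha}.
\]
With $y=\tau-\alpha$, this says that
\begin{equation}\label{eq:budget}
\sum_{a:\,s_a>\alpha}\frac{(s_a-\tau)_+^2}{s_a-\alpha}\le g(y).
\end{equation}
The hint contributes $(d-y)^2/d$ to the left side, so $y\le b$ by~\eqref{eq:identity}. Set $\theta=y/b$. Then $\tau=\theta h(\eta)+(1-\theta)\alpha$, as required.

Every denominator in~\eqref{eq:budget} is at most $d$. Also, $g(\theta b)=\theta g(b)+(1-\theta)\delta+\theta(1-\theta)b^2/\alpha$. Therefore
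\[
\sum_a(s_a-\tau)_+^2\ \le\ d\,g(\theta b)=\theta(d-b)^2+(1-\theta)\left(d\delta+\theta\,\frac{db^2}{\alpha}\right).
\]
We have $d-b=\eta-h(\eta)$. Finally, $db^2/\alpha=fd^2/\eta\le fd\le f\delta$, so the last bracket is at most $(d+f)\delta=\delta^2$.
\end{proof}

The matching blocks are those of the lower bound in~\cite{KS26}. We include the short construction.

\begin{lemma}\label{lem:hint-block}
For every $\eta\in[\sqrt\alpha,1]$ and every $K$, there are random variables $Y,X_0,\ldots,X_K$ with $\Pr[X_a=X_{a'}]\le\alpha$ for $a\ne a'$, with $s_0=\eta$, and with $s_a=h(\eta)$ for $a\ge1$.
\end{lemma}

\begin{proof}
Let $Y=0$. Each $X_a$ is either $0$ or the symbol $a+1$, which no other variable uses. Let $X_0=0$ with probability $\eta$. Given $X_0$, let the other variables be independent. Each is $0$ with probability $\alpha/\eta$ if $X_0=0$, and with probability $\min(b,f)/f$ otherwise. Then $\Pr[X_a=X_0]=\alpha$ and $s_a=h(\eta)$ for $a\ge1$. Two distinct variables other than $X_0$ agree with probability at most $\alpha^2/\eta+b^2/f=\alpha$. If $\eta=1$, the case $X_0\ne0$ does not occur, and this probability is $\alpha^2$.
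\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
By Lemma~\ref{lem:dual}, it suffices to show that $\Phi(\lambda)=\Psi(\lambda)$ for $\lambda\ge\delta/2$.

Given a block, take $\eta,\theta,\tau$ from Lemma~\ref{lem:one-hint}. Maximizing over each $p_a\ge0$ separately gives
\begin{align*}
v-\lambda u&=\tau+\sum_a\bigl(p_a(s_a-\tau)-\lambda p_a^2\bigr)\ \le\ \tau+\frac1{4\lambda}\sum_a(s_a-\tau)_+^2\\
&\le\ \theta\left(h(\eta)+\frac{(\eta-h(\eta))^2}{4\lambda}\right)+(1-\theta)\left(h(1)+\frac{(1-h(1))^2}{4\lambda}\right)\ \le\ \Psi(\lambda).
\end{align*}
Conversely, fix $\eta$ and let $x=(\eta-h(\eta))/(2\lambda)$. This lies in $[0,1]$ because $\lambda\ge\delta/2$. In Lemma~\ref{lem:hint-block}, put mass $x$ on $X_0$ and mass $(1-x)/K$ on each other $X_a$. As $K\to\infty$,
\begin{equation}\label{eq:limit}
v-\lambda u\ \longrightarrow\ x\eta+(1-x)h(\eta)-\lambda x^2=h(\eta)+\frac{(\eta-h(\eta))^2}{4\lambda}.
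\end{equation}
Hence $\Phi(\lambda)\ge\Psi(\lambda)$.
\end{proof}

Next, we evaluate the formula when the inner distance is at most $4/5$.

\begin{theorem}\label{thm:closed}
Suppose $\alpha\ge1/5$, and let $\lambda_1=\delta(1+\sqrt\alpha)/(4\sqrt\alpha)$. Then
\[
\beta_\infty^*(\alpha,R)=\begin{cases}
\sqrt\alpha+\lambda_1R, & \sqrt R\le 2\sqrt\alpha/(1+\sqrt\alpha),\\
\alpha+\delta\sqrt R, & \text{otherwise.}
\end{cases}
\]
\end{theorem}

\begin{proof}
We claim that for every $\eta\in[\sqrt\alpha,1]$, writing $h=h(\eta)$,
\begin{equation}\label{eq:claim}
(\eta-h)^2\le4\lambda_1(\sqrt\alpha-h).
\end{equation}
At $\eta=1$, both sides equal $\delta^2$. For $\eta<1$, the condition $b\le f$ is equivalent to
\[
d^2+(3\alpha-1)d-\alpha\delta\le0,
\]
that is, to $d\le d_c$, where $d_c$ is the positive root of this quadratic. The condition holds at $\eta=\sqrt\alpha$, and the quadratic is positive at $d=\delta$, so $\sqrt\alpha-\alpha\le d_c<\delta$. At $d=\sqrt\alpha+\alpha$, the quadratic equals $(\sqrt\alpha+\alpha)(5\alpha-1)\ge0$, so $d_c\le\sqrt\alpha+\alpha$.

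\textbf{Regime 1 ($d\le d_c$):} Here $(\eta-h)^2=d\,g(b)=d(\sqrt\alpha+h)(\sqrt\alpha-h)/\alpha$. So it suffices to show that $d(\sqrt\alpha+h)\le4\alpha\lambda_1=\delta(\sqrt\alpha+\alpha)$. Since $h\le\alpha+f=1-d$, this follows from
\[
\delta(\sqrt\alpha+\alpha)-d(\sqrt\alpha+1-d)=(\delta-d)(\sqrt\alpha+\alpha-d)\ge0 .
\]

\textbf{Regime 2 ($d_c\le d\le\delta$):} Here $h$ is linear in $\eta$, so the left side of~\eqref{eq:claim} is convex and the right side is linear. The inequality holds at both endpoints, and hence in between.

By~\eqref{eq:claim}, $\Psi(\lambda)=\sqrt\alpha$ for $\lambda\ge\lambda_1$. For $\lambda\le\lambda_1$, the bound $(\eta-h)^2\le\delta^2$ gives
\[
\Psi(\lambda)\le\sqrt\alpha+\frac{\delta^2}{4\lambda}-\frac{\delta^2}{4\lambda_1}=\alpha+\frac{\delta^2}{4\lambda},
\]
and $\eta=1$ attains this. Thus $\Psi(\lambda)+\lambda R$ is minimized at $\lambda=\min\{\lambda_1,\ \delta/(2\sqrt R)\}$, which is at least $\delta/2$. Substituting this value gives the theorem.
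\end{proof}

Finally, we compare the threshold with the Johnson agreement $\sqrt{\alpha+\delta R}=1-J_\infty(\delta(1-R))$.

\begin{theorem}\label{thm:strict}
For all $\alpha,R\in(0,1)$, we have $\beta_\infty^*(\alpha,R)<\sqrt{\alpha+\delta R}$.
\end{theorem}

\begin{proof}
Let $\beta=\sqrt{\alpha+\delta R}$ and $\lambda=\delta/(2\beta)\ge\delta/2$. Let $\eta$ attain the maximum in $\Psi(\lambda)$, and set $x=(\eta-h(\eta))/(2\lambda)$ and $v=x\eta+(1-x)h(\eta)$. Then $\Psi(\lambda)=v-\lambda x^2$. Apply~\eqref{eq:moment} with $z=p$ to the blocks used in~\eqref{eq:limit}. Since $(\E\,T)^2\le\E\,T^2$, letting $K\to\infty$ gives $v^2\le\alpha+x^2(\eta-\alpha)$. Hence
\[
2\beta\bigl(\Psi(\lambda)+\lambda R\bigr)=v^2+\beta^2-(v-\beta)^2-\delta x^2+\delta R\ \le\ 2\beta^2-(v-\beta)^2-(1-\eta)x^2 .
\]
The last two terms cannot both vanish. Indeed, if $x=0$, then $v\le\sqrt\alpha<\beta$. If $\eta=1$, then $x=\beta$ and $v=\alpha+\delta\beta>\beta$. So $\beta_\infty^*\le\Psi(\lambda)+\lambda R<\beta$.
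\end{proof}

\section{The threshold for \texorpdfstring{$q$}{q} small}\label{sec:small}

The blocks of Lemma~\ref{lem:hint-block} give every word its own symbol, which is impossible over a fixed alphabet. The radius can therefore be larger for finite $q$. In this section we work with errors instead of agreements. We fix $q$ and $\delta$, and we regard $\rho_q^*$ as a convex function of $R$.

\begin{theorem}\label{thm:small}
Let $q$ be finite, and let $\rho_q$ be as in~\eqref{eq:rho}. For all $R\in(0,1)$,
\[
\rho_q^*(R)\ \ge\ \rho_q(R)\ \ge\ J_q(\delta(1-R)).
\]
The second inequality is strict if $R>R_0$. The first is an equality in each of the following cases:
\begin{enumerate}[(i)]
\item $R\ge R_1$;
\item $q=2$, $2/\delta$ is an integer, and $R\ge R_0$;
\item $(q-1)\sqrt R\le J_q(\delta(1-R))$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of the inequalities]
Let $J=J_q(\delta)$ and $x_1=\sqrt{R_1}=\delta/(2J)$. Since $\delta=2J-J^2/\kappa$ and $0<J<\kappa$, we have $x_1=1-J/(2\kappa)\in(1/2,1)$. It follows that $J<\delta$ and $R_0=x_1(1-x_1)<R_1$.

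We first check that $\rho_q$ is convex and decreasing on $[0,1]$. The tangent to the convex function $\delta(1-\sqrt u)$ at $u=R_1$ has slope $-\delta/(2x_1)=-J$. Its value at $R_0$ is
\[
\delta\left(1-\frac{x_1^2+R_0}{2x_1}\right)=\frac\delta2 .
\]
So the middle piece of~\eqref{eq:rho} is this tangent. The first piece is convex and decreasing. It also equals $\delta/2$ at $R_0$, because $2(\delta/2)-(\delta/2)^2/\kappa=\delta(1-R_0)$. Its slope there is $-\delta/(2-\delta/\kappa)$, which is at most $-\delta/(2-J/\kappa)=-J$. Hence $\rho_q$ is convex and decreasing.

Next, every block of cost $u$ and value $1-e$ satisfies $e\ge\rho_q(u)$. For $u\le R_0$, this is Lemma~\ref{lem:basic}(a). For $u\ge R_0$, we have both $\rho_q(u)\le\delta/2$ and $\rho_q(u)\le\delta(1-\sqrt u)$, so it follows from Lemma~\ref{lem:basic}(b). Applying Jensen's inequality in Optimization~\ref{opt:main} gives $\rho_q^*(R)\ge\rho_q(R)$.

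For the comparison with the Johnson radius, let $0<x<1$ and $e=\delta(1-x)$. Then
\[
2e-e^2/\kappa-\delta(1-x^2)=\delta(1-x)^2(1-\delta/\kappa)>0,
\]
and so
\begin{equation}\label{eq:beats}
\delta(1-x)>J_q(\delta(1-x^2)).
\end{equation}
This proves strictness for $R\ge R_1$. On $[R_0,R_1]$, the difference $\rho_q(R)-J_q(\delta(1-R))$ is concave, zero at $R_0$ and positive at $R_1$. It is therefore positive on $(R_0,R_1]$.
\end{proof}

\begin{proof}[Proof of the equality cases]
Let $x=\sqrt R$, and take $Y=0$ in all three cases. In (i) and (iii), we put mass $x$ on a hint $X_0$ and mass $(1-x)/K$ on each of $X_1,\ldots,X_K$. The cost tends to $R$ as $K\to\infty$. Since $\rho_q^*$ is continuous at $R$, it is enough to construct such blocks with $1-v\le\rho_q(R)$.

(i) Let $X_0=0$. Let the other variables be independent, each equal to $0$ with probability $\alpha$ and otherwise uniform on the nonzero symbols. Each agrees with $X_0$ with probability $\alpha$. Two of them agree with probability $\alpha^2+\delta^2/(q-1)\le\alpha$, because $\delta/(q-1)\le\alpha$. We get $1-v=\delta(1-x)$.

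(ii) Let $\ell=2/\delta$, let $I$ be uniform on $[\ell]$, and let $X_a=\1[I=a]$ for $a\in[\ell]$. Two of these variables differ with probability $\delta$. With $p$ uniform, the cost is $1/\ell=R_0$ and $1-v=\delta/2$. So $\rho_q^*=\rho_q$ at $R_0$, and also at $R_1$ by (i). Between these points, $\rho_q^*$ is convex and $\rho_q$ is linear, so $\rho_q^*\le\rho_q$.

(iii) Let $\rho=J_q(\delta(1-R))$. Let $\mu$ be the distribution with mass $1-\rho$ on $0$ and mass $\rho/(q-1)$ on each other symbol. Then $\|\mu\|^2=1-(2\rho-\rho^2/\kappa)=\alpha+\delta x^2$. By the hypothesis and~\eqref{eq:beats},
\[
x\le\frac{\rho}{q-1}\le\frac1q<\alpha+\delta x<1-\rho .
\]
We can therefore choose the law of $X_0$ so that $\E\,\mu(X_0)=\alpha+\delta x$. Moreover, $\nu=(\mu-x\1_{X_0})/(1-x)$ is always a probability vector. Given $X_0$, draw $X_1,\ldots,X_K$ independently from $\nu$. For distinct $a,a'\ge1$,
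\[
\Pr[X_a=X_0]=\frac{\alpha+\delta x-x}{1-x}=\alpha,\qquad
\Pr[X_a=X_{a'}]=\frac{\|\mu\|^2-2x(\alpha+\delta x)+x^2}{(1-x)^2}=\alpha .
\]
The value is $x\Pr[X_0=0]+(1-x)\E\,\nu(0)=\mu(0)$. Thus $1-v=\rho\le\rho_q(R)$.
\end{proof}

\section{Decoding concatenated RS codes}\label{sec:decode}

We now make the threshold algorithmic. We use the soft-decision form of the Guruswami-Sudan algorithm, which allows a weight for every symbol in every position.

\begin{theorem}[{\cite{GS99}; see \cite[Chapter~6]{Gur04} and \cite{KV03}}]\label{thm:gs}
Let $C\subseteq\F_Q^n$ be a Reed-Solomon code of dimension $k\ge2$. Given rational weights $w_{i,a}\in[0,1]$ for $i\in[n]$ and $a\in\F_Q$, and given $\xi>0$, one can find all $c\in C$ with
\[
\sum_iw_{i,c_i}>\sqrt{(k-1)\sum_{i,a}w_{i,a}^2}+\xi
\]
in time polynomial in $n$, $Q$, $1/\xi$ and the bit length of the weights.
\end{theorem}

\begin{theorem}\label{thm:decode}
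Consider a $(q,\alpha,R)$-concatenated code whose outer code is a Reed-Solomon code over $\F_Q$ of dimension $k\ge2$, with $R=(k-1)/n$, and whose inner codes are given as tables. Given a word $r$, a rational $\epsilon\in(0,1]$ and a rational $\beta\ge\beta_q^*(\alpha,R)+\epsilon$, one can find all codewords of agreement at least $\beta$ with $r$ in time $\poly(n,m,Q,1/\epsilon)$.
\end{theorem}

\begin{proof}
The algorithm computes all the agreements $s_{i,a}$. It then performs the following steps for each positive integer multiple $\lambda$ of $\epsilon/2$ with $\lambda\le n+1/2$.
\begin{enumerate}
\item For each $i$, find the number $t_i$ with $\sum_a(s_{i,a}-t_i)_+=2\lambda$, and set $p_{i,a}=(s_{i,a}-t_i)_+/(2\lambda)$.
\item Run the algorithm of Theorem~\ref{thm:gs} with weights $p_{i,a}$ and $\xi=\epsilon/8$.
\item Output $\varphi(c)$ for each returned $c$ with $\agree(\varphi(c),r)\ge\beta$.
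\end{enumerate}
The equation in the first step is piecewise linear and is solved exactly by sorting the $s_{i,a}$. There are $O(n/\epsilon)$ values of $\lambda$, so the running time is as claimed.

For correctness, take $\lambda^*\le1/R\le n$ from Lemma~\ref{lem:dual}, and consider an iteration with $\lambda\in[\lambda^*,\lambda^*+\epsilon/2]$. Since $\Phi$ is nonincreasing,
\begin{equation}\label{eq:grid}
\Phi(\lambda)+\lambda R\le\beta^*+\epsilon/2 .
\end{equation}
Each $p_i$ is a probability vector, and $s_{i,a}\le t_i+2\lambda p_{i,a}$, with equality whenever $p_{i,a}>0$. Hence $\langle p_i,s_i\rangle=t_i+2\lambda\|p_i\|^2$. Position $i$, with the distribution $p_i$, is a block, so $\langle p_i,s_i\rangle-\lambda\|p_i\|^2\le\Phi(\lambda)$. Thus $t_i\le\Phi(\lambda)-\lambda\|p_i\|^2$, and for every $a$,
\begin{equation}\label{eq:pointwise}
s_{i,a}\le\Phi(\lambda)-\lambda\|p_i\|^2+2\lambda p_{i,a}.
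\end{equation}

Now let $c\in C$ satisfy $\agree(\varphi(c),r)\ge\beta$. Put $P=\frac1n\sum_i\|p_i\|^2$ and $W=\frac1n\sum_ip_{i,c_i}$. Averaging~\eqref{eq:pointwise} with $a=c_i$ and using~\eqref{eq:grid}, we get
\[
\beta^*+\epsilon\le\beta^*+\epsilon/2-\lambda(P+R)+2\lambda W .
\]
By the AM-GM inequality and $\lambda<2n$,
\[
W\ \ge\ \frac{P+R}{2}+\frac{\epsilon}{4\lambda}\ >\ \sqrt{PR}+\frac{\epsilon}{8n}.
\]
After multiplying by $n$, this is the condition of Theorem~\ref{thm:gs}. So $c$ is found.
\end{proof}

\begin{remark}[The Johnson radius without slack]
Let $q$ be finite and let $\delta m$ be an integer. Suppose a codeword is at relative distance $e<J_q(\delta(1-R))$ from $r$. Then $\delta(1-R)-(2e-e^2/\kappa)$ is a positive multiple of $1/((q-1)n^2m^2)$, so $e\le J_q(\delta(1-R))-1/(2qn^2m^2)$. By Theorems~\ref{thm:small} and~\ref{thm:decode}, all codewords strictly within the Johnson radius can thus be found in time $\poly(n,m,q,Q)$.
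\end{remark}

\begin{remark}[Justesen codes]
Suppose a $\gamma$ fraction of the inner codes have no distance guarantee. In those positions,~\eqref{eq:pointwise} holds with $1$ in place of $\Phi(\lambda)$. Since $\Phi(\lambda)\ge0$, the same algorithm decodes up to radius $\rho_q^*-\gamma-\epsilon$. This covers Justesen codes~\cite{Jus72}, where $\gamma=o(1)$.
\end{remark}

We finish by showing that linearity and the Reed-Solomon structure do not, in general, allow a larger radius. We use the following result~\cite[Theorem~1.1]{AGG26}. Let $\ell$ be a prime power, $R=(1-1/\ell)^2$ and $n=\ell^{4t}$. Then the full-length Reed-Solomon code of rate $R$ over $\F_n$ has $n^{\Omega_\ell(\log n)}$ codewords at relative distance $1-\sqrt R+O_\ell(n^{-1/4})$ from some word $y$.

\begin{theorem}\label{thm:rs-tight}
Let $q$ be a prime power, $0<\delta<\kappa$ and $\epsilon>0$. Let $\ell$ be any power of $q$ large enough that $R=(1-1/\ell)^2\ge R_1$. For infinitely many $n$, there is an $\F_q$-linear $(q,\alpha,R)$-concatenated code, with a Reed-Solomon outer code of length $n$ and rate $R$ and an inner code of length $O(\log n)$, that has $n^{\Omega(\log n)}$ codewords in a ball of radius $\rho_q^*(R)+\epsilon$.
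\end{theorem}

\begin{proof}
Take the outer code and the word $y$ above, with $t$ large. Fix a small $\gamma>0$. By the Chernoff bound, a random $\F_q$-linear map from $\F_n$ to $\F_q^{m_0}$, for a suitable $m_0=O(\gamma^{-2}\log n)$, sends every nonzero element to a word of relative weight $\kappa\pm\gamma$ with positive probability. Pad such a map with zeros to length $m=\lfloor(\kappa-\gamma)m_0/\delta\rfloor$. For $\gamma$ small enough, this gives a linear inner code $\varphi$ in which all pairwise distances lie in $[\delta,\delta+\epsilon/2]$. The encodings of the outer codewords near $y$ are then within distance
\[
(\delta+\epsilon/2)\bigl(1-\sqrt R+o(1)\bigr)\le\delta(1-\sqrt R)+\epsilon
\]
of $(\varphi(y_1),\ldots,\varphi(y_n))$. By Theorem~\ref{thm:small}(i), $\delta(1-\sqrt R)=\rho_q^*(R)$.
\end{proof}

\end{document}
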